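\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathbf D}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\nn}{\mathfrak n}
\newcommand{\unu}{\underline\nu}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\curl}{\mathrm{curl}\,}

\title[The bounded $L^2$ curvature theorem]{A normal form proof of the bounded $L^2$ curvature theorem}
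\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel, for large data and with propagation of higher regularity. It uses no eikonal equation, null hypersurface or parametrix. In spatially harmonic coordinates, after taking two curls, the dangerous quadratic terms of the Einstein equations vanish to second order on collinear interactions. They can therefore be removed by a normal form which gains half a derivative. The resulting errors are controlled by an induction on frequency scales and by a Strichartz estimate with a large loss, which follows from the flat one.
\end{abstract}

\maketitle

\section{Introduction}

The bounded $L^2$ curvature theorem bounds from below the lifespan of a vacuum space-time in terms of the $L^2$ norm of the initial curvature and the initial volume radius. Its proof occupies the paper \cite{KRS} and the five companion papers \cite{Sz1,Sz2}. We give a different proof, which uses no result from those papers.

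Besides the equations of a maximal foliation, we rely on three things: the existence of harmonic coordinates (Theorem \ref{th:harm}), one Strichartz estimate in Minkowski space (inequality \eqref{flat}), and textbook elliptic regularity and Littlewood--Paley product rules.

\subsection{Initial value problem}
A vacuum space-time is a Lorentzian $4$-manifold $(\mathcal M,\mathbf g)$ with $\mathbf{Ric}=0$. Its Cauchy data are the metric $g$ and the second fundamental form $k$ of a space-like slice $\Si_0$. Local existence goes back to \cite{CB}. Energy estimates give it for $(g,k)\in H^s\times H^{s-1}$ with $s>5/2$, see \cite{HKM}, while the scaling exponent is $s=3/2$.

\subsection{The bounded $L^2$ curvature theorem}
Klainerman conjectured in \cite{K} that $s=2$ suffices. The obstacle appears in the energy identity for the curvature tensor $\R$, whose error term has the form $\int k\,\R\,\R$. At this regularity $k$ is not controlled in $L^1_tL^\infty_x$.

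In \cite{KRS} this term is estimated by expanding $k$ in curved plane waves and using the curvature flux through their null wave fronts. Most of the work lies in constructing and controlling that expansion with only $L^2$ curvature. We use instead that such terms are time derivatives of much smaller quantities, up to errors that can be estimated crudely.

\subsection{Brief history}
Bahouri--Chemin \cite{BC} and Tataru \cite{Ta1} first went below $s=5/2$, by summing Strichartz estimates over short, frequency dependent time intervals. Our Lemma \ref{le:str} is the most elementary form of their idea. The range $s>2$ was reached in \cite{KR1,ST}, and in \cite{W} for the spatially harmonic gauge of Andersson--Moncrief \cite{AM}. For general quasilinear wave equations this range is sharp \cite{L}. Further progress needs null structure, in the spirit of \cite{KM}. This was achieved for the Einstein equations in \cite{KRS}, through a Yang--Mills formulation in a Coulomb frame. Czimek \cite{Cz} localized the theorem, using it as a black box.

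The work closest to ours in method is that of Ai, Ifrim and Tataru \cite{AIT} on time-like minimal surfaces; see also \cite{MR}. They combine normal forms \cite{Sh} with lossy Strichartz estimates. They quantize in the Weyl calculus and build their corrections one dyadic scale at a time, following Tao's renormalization \cite{Tao}. We take this general plan from them, and frequency envelopes from \cite{Tao}.

The Einstein equations require three further ingredients. The null structure has to be separated from the gauge terms. The normal form has a symbol which is singular at collinear frequencies, and we handle it with Hilbert space valued multipliers. Finally, the gauge has to be localized without changing the given foliation. Our induction is modelled on Young's integration of H\"older paths \cite{Y}, and Lemma \ref{le:peller} is an elementary case of Peller's commutator estimates \cite{Pel}.

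\section{Statement of the main results}

\subsection{Maximal foliations}
Let $\Si_t$ be a maximal foliation with unit normal $\mathbf T$ and lapse $n$. We identify the slices with one manifold $\Si$ along the flow of $\pa_t=n\mathbf T$. Then (see \cite{CK})
\begin{gather}
\mathrm{tr}\,k=0,\qquad \nabla^ak_{ab}=0,\qquad R_{scal}=|k|^2,\qquad \Delta n=n|k|^2,\label{constr}\\
\pa_tg=-2nk,\qquad \pa_tk_{ab}=-\nabla_a\nabla_bn+n(R_{ab}-2k_{ac}k^c{}_b).\label{evol}
\end{gather}
In particular the volume form does not depend on $t$. The tensor $\R$ is equivalent to $W=E+iH$, where $E=\Ric-k^2$ and $H=\curl k$. With the symmetrized curl, the Bianchi equations read
\begin{equation}\label{bianchi}
\pa_tW=in\,\curl W+(nk,\nabla n)*W.
\end{equation}
Here and below $*$ denotes a bilinear expression with coefficients depending smoothly on $g$. We set
\[
\A_m(t)=\sum_{j\le m}\big(\|\nabla^j\Ric\|_{L^2(\Si_t)}+\|\nabla^{j+1}k\|_{L^2(\Si_t)}\big).
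\]

As in \cite{KRS}, the theorem is an a priori estimate for classical solutions. These are smooth, with complete asymptotically flat slices and $n\to1$ at infinity. We use this only qualitatively. On compact time intervals, $n$, $k$, $\Ric$ and their derivatives are bounded, each $\A_m$ is finite and continuous, and we may integrate by parts.

\subsection{Main theorem}
Let $B^t(o,r)$ be the geodesic ball in $\Si_t$. The volume radius on scales $\le r$ is
\[
r_{vol}(\Si_t,r)=\inf_{o\in\Si,\ r'\le r}|B^t(o,r')|/r'^3 .
\]

\begin{theorem}[Main theorem]\label{th:main}
Consider a classical vacuum solution with a maximal foliation, and suppose $r_{vol}(\Si_0,1)>0$. There are $T,C>0$, depending only on upper bounds for $\|\Ric\|_{L^2(\Si_0)}$, $\|\nabla k\|_{L^2(\Si_0)}$ and a lower bound for $r_{vol}(\Si_0,1)$, such that the following hold on all slices with $0\le t\le T$.
\begin{enumerate}
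\item \textbf{$L^2$ regularity.} $\|\R\|_{L^2(\Si_t)}+\|\nabla k\|_{L^2(\Si_t)}\le C$ and $r_{vol}(\Si_t,1)\ge1/C$.
\item \textbf{Higher regularity.} For every $m$ there is $C_m$, depending only on $C$ and $m$, with
\[
\A_m(t)+\sum_{j\le m}\|\D^j\R\|_{L^2(\Si_t)}\le C_m\A_m(0).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{constr} and \eqref{evol}, $\frac d{dt}\int|k|^2=2\int nk\cdot\Ric$, so $\|k\|_{L^2}$ also stays bounded if it is initially finite. Classical local existence in the maximal foliation \cite[Chapter 10]{CK} then continues the solution up to time $T$, as in \cite{KRS}.
\end{remark}

\subsection{Reduction to small initial data}
\begin{theorem}[\cite{An}, {\cite[Theorem 5.4]{Pe}}]\label{th:harm}
For all $c_1,c_2,c_3>0$ there is $r_0>0$ with the following property. If a complete Riemannian $3$-manifold has $\|\Ric\|_{L^2}\le c_1$ and volume radius at least $c_2$ on scales $\le1$, then each ball of radius $r\le r_0$ carries harmonic coordinates in which $(1+c_3)^{-1}\delta\le g\le(1+c_3)\delta$ and $r\int|\pa^2g|^2\le c_3$.
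\end{theorem}

Thus $r_{vol}(\Si_0,r)\ge3$ for a controlled $r>0$. Multiplying all lengths and times by $\ell$ multiplies $\A_0$ by $\ell^{-1/2}$ and preserves $n$. So Theorem \ref{th:main} follows by rescaling from the next statement. No gluing is needed.

\begin{theorem}[Main theorem, small data]\label{th:small}
There are universal $L,\kappa_0,T>0$ such that, if $\A_0(0)\le\kappa_0L^{-1/2}$ and $r_{vol}(\Si_0,L)\ge3$, then for $t\le T$ we have $r_{vol}(\Si_t,L)\ge1/10$, and Theorem \ref{th:main}(2) holds for all $m\ge0$ with $C_m$ depending only on $m$.
\end{theorem}

\subsection{Strategy of the proof}
The following description is only a guide.

\smallskip\noindent\textbf{Step A (Double null structure).} We work in local harmonic coordinates on the slices and apply a flat curl to each index of $g$ and $k$. This removes the worst lapse and shift terms. What remains is a half-wave equation for a quantity $u$ at the level of curvature. Its quadratic terms are $O(\theta^2)$ when the interacting waves make an angle $\theta$.

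\smallskip\noindent\textbf{Step B (Strichartz estimate with loss).} At frequency $\nu$, Bernstein's inequality bounds $(\pa g,k)$ in $L^\infty$ by $\nu^{1/2}$. Freezing coefficients improves this to $\nu^{2/5}$ in $L^2_tL^\infty_x$. Any exponent below $1/2$ would reflect the same gain.

\smallskip\noindent\textbf{Step C (Normal form).} The resonance function of three waves with lowest frequency $\nu$ is at least of size $\nu\theta^2$. Dividing by it costs exactly the factor $\theta^2$ from Step A. The correction has relative size $\nu^{-1/2}$, and its errors have size $\nu^{-1/2}\nu^{2/5}$, which is summable.

\smallskip\noindent\textbf{Step D (Induction on scales).} Step C fails when one wave has frequency $\la\gg\nu$, because that wave solves its equation only up to an error $\la^{2/5}$. We show that, for every $\mu$, it is within $\mu^{-1/2}$ of a wave whose error is about $\mu^{2/5}$. This is proved by correcting the interactions with $\nu>\mu$, and each of these corrections needs the same statement only at the higher level $\nu^{9/8}$.

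\subsection{Structure of the paper}
Section \ref{s:boot} reduces the $L^2$ bound to two propositions. The first is proved in Section \ref{s:chart}. Sections \ref{s:simple}--\ref{s:nf} carry out Steps A--D, and Section \ref{s:local} deduces the second proposition. Section \ref{s:high} treats higher regularity.

\section{The bootstrap argument}\label{s:boot}

\subsection{Main bootstrap assumptions}
We assume that on an interval $[0,T^*]$
\begin{equation}\label{boot}
\A_0(t)\le L^{-1/2},\qquad r_{vol}(\Si_t,L)\ge1/10 .
\end{equation}
We write $B_r=\{|x|<r\}$ for coordinate balls.

\begin{proposition}\label{pr:chart}
Suppose $L$ is larger, and $T^*$ smaller, than suitable universal constants. For each $o\in\Si$ there are smooth functions $x^i$ on $[0,T^*]\times\Si$ with these properties.
\begin{enumerate}
\item $x(t,\cdot)$ is a harmonic chart from a set $\mathcal O_t\subset B^0(o,20)$ onto $B_{18}$, and it maps $B^0(o,1)$ into $B_2$. In this chart $|g-\delta|\le10^{-2}$ and $\|\pa g\|_{L^6}\les1$.
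\item On $\mathcal O_t$ we have $n\approx n(t,o)\le1$, and the shift $\beta=-n\mathbf T(x)$ satisfies $|\beta|\les n(t,o)$.
\end{enumerate}
Moreover $r_{vol}(\Si_t,L)\ge1/6$.
\end{proposition}

Let $\alpha(t)$ be defined like $\A_m(t)$, with $\mathcal O_t$ in place of $\Si_t$. In a chart we measure $W$ by its components in the orthonormal frame $g^{-1/2}\pa$.

\begin{proposition}\label{pr:local}
For each $m\ge0$ and $\kappa>0$ there is $\tau\in(0,1]$ such that, for every $I=[t_0,t_1]\subset[0,T^*]$ of length at most $\tau$,
\[
\|W(t_1)\|_{H^m(B_3)}\le C_m\,\alpha(t_0)+\kappa\,\bar\alpha,\qquad
\bar\alpha:=\alpha(t_0)+\alpha(t_1)+\tau^{-1/2}\|\alpha\|_{L^2(I)} .
\]
The constant $C_m$ depends only on $m$.
\end{proposition}

\subsection{Proof of the $L^2$ bound}\label{s:L2}
Integration by parts, \eqref{constr} and the identity $\mathrm{tr}\,k^4=\frac12|k|^4$ give, as in \cite[Section 8]{KR2},
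\[
\int|\nabla k|^2+|k|^4=\int|H|^2-3E\cdot k^2 .
\]
Hence $\A_0\approx\|W\|_{L^2}$. Let $o$ run through a maximal $1$-separated subset of $\Si_0$. At each time the sets $\{|x|<2\}$ cover $\Si$, and the sets $\mathcal O_t$ have bounded overlap. Square and sum Proposition \ref{pr:local} with $m=0$ and $t_0=0$. For $T^*\le\tau$ we get
\[
\A_0(t)\le C\A_0(0)+C\kappa\sup_{[0,T^*]}\A_0 .
\]
For small $\kappa$ this gives $\A_0(t)\le2C\A_0(0)$. Take $\kappa_0=1/(4C)$. Both assumptions \eqref{boot} are then strictly improved. By continuity they hold up to a universal time $T$, and so does the bound $\A_0(t)\les\A_0(0)$.

\section{Proof of Proposition \ref{pr:chart}}\label{s:chart}

\subsection{Preliminaries}
Apply Theorem \ref{th:harm} to $\Si_t$ rescaled by $1/L$, with $c_3=10^{-4}$. We obtain harmonic coordinates on all balls of radius $r_0L$, and we take $L$ so large that $r_0L\ge200$. Local Sobolev, Poincar\'e and elliptic estimates then hold with constants independent of $L$. Since $|k|^2=R_{scal}$, the tensor $k$ is bounded in $H^1$ on unit balls.

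The maximum principle gives $0<n\le1$. Apply Harnack's inequality and elliptic regularity to $\Delta n=n|k|^2$ at the scale $r_0L$. In terms of Besov spaces, $H^1\cdot H^1\subset B^{1/2}_{2,1}$ and $B^{5/2}_{2,1}\subset C^1$, so
\begin{equation}\label{logn}
|\nabla\log n|\les L^{-1}.
\end{equation}

\subsection{Construction of the coordinates}
Let $y$ be harmonic coordinates on $\Si_0$ centred at $o$. Choose a smooth $U:\Si\to[0,1]$ which vanishes for $|y|\le20$ and equals $1$ outside $\{|y|<30\}$. Choose a cutoff $\psi$ which equals $1$ for $|y|\le30$ and is supported in $\{|y|<50\}$. The function $f=(-\Delta_{g(0)}+U)(\psi y)$ is bounded, and it is supported in $\{20\le|y|\le50\}$. Keeping $U$ and $f$ independent of $t$, define $x(t)\in H^1(\Si_t)$ by
\[
(-\Delta_{g(t)}+U)\,x=f .
\]
The set $\{U<1\}$ has constant volume, less than half that of any ball of radius $100$. Poincar\'e's inequality on such balls gives $\int|\nabla\varphi|^2+U\varphi^2\gtrsim\|\varphi\|_{H^1}^2$. So $x$ is well defined and smooth, and $x(0)=\psi y$. Local elliptic regularity bounds $\nabla x$ in $L^\infty$, and $\nabla^2x$ in $L^6$ on unit balls.

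Put $\bar n(t)=\sup_{|y|\le50}n\le1$. Testing the equation with $n^2x$ gives
\[
\int|\nabla(nx)|^2+U|nx|^2=\int n^2f\cdot x+|\nabla n|^2|x|^2 .
\]
For large $L$, \eqref{logn} then yields $\|nx\|_{H^1}\les\bar n$. Summing local estimates, $\|nk\nabla x\|_{L^2}\les\bar n$. By \eqref{constr} and \eqref{evol}, $\dot x=\pa_tx$ solves
\begin{equation}\label{xdot}
(-\Delta+U)\dot x=2\nabla_a(nk^{ab}\nabla_bx)=2k^{ab}\nabla_a(n\nabla_bx).
\end{equation}
The first form of the right-hand side gives $\|\dot x\|_{H^1}\les\bar n$. The second form and local regularity give $|\dot x|\les\bar n+n$. In particular $|x(t)-\psi y|\les T^*$ everywhere.

\subsection{The functions $x^i$ form a chart}
Let $G^{ij}=g(\nabla x^i,\nabla x^j)$. The bounds above show that $\|\pa_tG\|_{L^2(\Si)}\les1$ and that $G(t)$ is uniformly $C^{1/2}$ on $\Si_t$.

Suppose $|y(o')|\le19$. Along any path from $o'$ to $\{|y|=20\}$ the function $x(t)$ changes by at least $1/2$. Hence $B^t(o',r)\subset\{|y|<20\}$ for $r$ below a universal constant. Averaging over this ball,
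\[
|G(t,o')-\delta|\le10^{-3}+Cr^{1/2}+CT^*r^{-3/2}.
\]
Choose $r$ and then $T^*$ small. Then $x(t)$ is a local diffeomorphism on $\{|y|\le19\}$, harmonic there, with positive Jacobian. Over $B_{18}$ it is proper and has degree one, so it is a diffeomorphism. This proves (1).

Points at distance at most $1$ at time $0$ lie in a common chart, so they are at distance at most $2$ at time $t$. Hence $d_t\le2d_0+2$. With \eqref{logn} this gives $n\approx n(t,o)$ on $\{|y|\le50\}$, and (2) follows.

For $r\le10$ the charts give $|B^t(o,r)|\ge r^3$. For $10\le r\le L$ we have $B^t(o,r)\supset B^0(o,2r/5)$, whose volume is constant in time and at least $3(2r/5)^3>r^3/6$. \qed

\section{Simple consequences of the bootstrap assumptions}\label{s:simple}

We now fix a chart, the interval $I$ and the integer $m$. Implicit constants may depend on $m$. We use $\int n(t,o)\,dt$ as time variable and call it $t$ again. This only shortens $I$ and decreases $\|\alpha\|_{L^2(I)}$, so it suffices to prove Proposition \ref{pr:local} in the new variable. Now $n\approx1$ and $|\beta|\les1$. We shall never differentiate $n$ or $\beta$ in time.

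\subsection{The equations in the chart}
Let $D_t=\pa_t-\beta^a\pa_a$ and $v=-2k$. In harmonic coordinates
\[
R_{ij}=-\tfrac12g^{ab}\pa_a\pa_bg_{ij}+g^{ab}g^{cd}(\pa_ag_{ic}\pa_bg_{jd}-\Gamma_{i,ac}\Gamma_{j,bd}).
\]
Therefore \eqref{evol} becomes
\begin{align}
D_tg_{ij}&=nv_{ij}+g_{aj}\pa_i\beta^a+g_{ia}\pa_j\beta^a,\label{eq:g}\\
D_tv_{ij}&=n(g^{ab}\pa_a\pa_bg_{ij}+Q_{ij})+2\nabla_i\nabla_jn+v_{aj}\pa_i\beta^a+v_{ia}\pa_j\beta^a,\label{eq:v}
\end{align}
where
\begin{equation}\label{eq:Q}
\begin{split}
Q_{ij}={}&g^{cd}\big(v_{ic}v_{jd}-g^{ab}\pa_ag_{ic}\pa_bg_{jd}\big)\\
&+g^{ab}g^{cd}\big(\pa_ag_{ic}\pa_dg_{jb}-\pa_ag_{ic}\pa_jg_{bd}-\pa_ig_{ac}\pa_bg_{jd}+\tfrac12\pa_ig_{ac}\pa_jg_{bd}\big).
\end{split}
\end{equation}
The harmonic condition is
\begin{equation}\label{gauge}
2g^{ab}\pa_ag_{bc}=g^{ab}\pa_cg_{ab}=\pa_c\log\det g .
\end{equation}

\subsection{Elliptic estimates}
Frequencies are dyadic numbers $\ge1$. We write $P_\la$ for the inhomogeneous Littlewood--Paley projections on $\mathbb R^3$, and $S_\la$ for the smooth projection to frequencies $\les\la$. We consider the weights
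\begin{equation}\label{weights}
\om(\la)=\la^m\quad\text{if }m\ge1,\qquad \om(\la)=\min(\la/\Lambda,1),\ \Lambda\ge1,\quad\text{if }m=0 .
\end{equation}
No implicit constant will depend on $\Lambda$. Set $\|f\|_{H^s_\om}^2=\sum\om(\la)^2\|P_\la f\|_{H^s}^2$ and $\EE(t)=\om(1)+\alpha(t)$.

We use the usual rules (see \cite{BCD})
\[
H^2\cdot H^s\subset H^s\ \ (0\le s\le2),\qquad B^{3/2}_{2,1}\cdot H^1\subset H^1,\qquad H^1\cdot H^1\subset B^{1/2}_{2,1},
\]
and the stability of $H^2$ under smooth functions. Their paraproduct proofs also give the tame versions, in which one factor at a time carries the weight.

\begin{lemma}\label{le:ell}
On $B_{16}$,
\begin{align*}
\|g\|_{H^2}+\|k\|_{H^1}+\|(n,\beta,\log\det g)\|_{B^{5/2}_{2,1}}&\les1,\\
\|g\|_{H^2_\om}+\|k\|_{H^1_\om}+\|(n,\beta,\log\det g)\|_{H^{5/2}_\om}&\les\EE .
\end{align*}
\end{lemma}

\begin{proof}
Put $F=(\pa g,k)$ and $\Delta=g^{ab}\pa_a\pa_b$. By \eqref{constr}, \eqref{xdot} and the formula for $R_{ij}$,
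\begin{gather*}
\Delta g_{ij}=-2R_{ij}+F*F,\qquad \pa k=\nabla k+F*F,\\
\Delta\log\det g=F*F,\qquad \Delta n=nF*F,\qquad \Delta\beta=nF*F+F*\pa n .
\end{gather*}
We know that $F$ is bounded in $L^4$. The first line gives $F\in H^1$, and the second line then gives the Besov bounds.

The term $F*F$ is half a derivative smoother than $\pa F$, so the weighted bounds for $F$ follow by iteration on nested balls. For $m=0$, interior regularity gives $\|F\|_{H^1_\om}\les\EE+\|F\|_{H^{1/2}_\om}$, and similarly with the weight $\sqrt\om$. We conclude by
\[
\|F\|_{H^{1/2}_\om}\les\Lambda^{-1/2}\|F\|_{H^1_{\sqrt\om}},\qquad \|F\|_{H^{1/2}_{\sqrt\om}}\les\Lambda^{-1/2}\|F\|_{H^1}.
\]
For $m\ge1$, differentiate the first line $m$ times and replace $\pa^m\Ric$, $\pa^m\nabla k$ by covariant derivatives. The nonlinear terms are bounded in $H^{-1/2}$ by $1+\|F\|_{H^m}$, and in $L^2$ by $1+\|F\|_{H^{m+1/2}}$. We conclude by induction on $m$. The second line and the tame product rules give the remaining bounds.
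\end{proof}

We record a consequence for $m\ge1$. Let $Z$ be $\Ric$, $\nabla k$ or $W$. Consider a product $\Pi_Z$ of one factor $Z$ and $r\ge1$ factors $F$, carrying at most $m-r$ derivatives in total. H\"older's and Sobolev's inequalities bound it in $L^2$ by $\|Z\|_{H^{s_0}}\prod\|F\|_{H^{1+s_i}}$, with $s_i\ge0$ and $\sum_{i\ge0}s_i=m-\frac12$. Interpolation gives, for any $\kappa>0$,
\begin{equation}\label{tame}
\|\Pi_Z\|_{L^2}\le\kappa\big(\|Z\|_{H^m}+\|Z\|_{L^2}\|F\|_{H^{m+1}}\big)+C_\kappa\|Z\|_{L^2}.
\end{equation}
Here $\|Z\|_{L^2}\les1$ and $\|F\|_{H^{m+1}}\les1+\alpha$. Comparing $\pa^j$ with $\nabla^j$, we get $\|Z\|_{H^m(B_{16})}\les\alpha$. This last bound also holds for $m=0$.

\subsection{Localization and frequency envelopes}
Write $\chi\prec\chi'$ if $\chi'=1$ near the support of $\chi$. Fix cutoffs $\chi_0\prec\chi_1\prec\chi_2\prec\chi_3$, with $\chi_0=1$ on $B_3$ and $\chi_3$ supported in $B_{15}$. Put
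\[
h[\chi]=\chi(g-\delta),\qquad v[\chi]=\chi v .
\]
From now on $g,n,\beta$ denote the extensions $\delta+h[\chi_2]$, $1+\chi_3(n-1)$, $\chi_3\beta$ to $\mathbb R^3$. The letter $Y$ denotes a component of $(\pa g,v[\chi_2])$. By \eqref{eq:g},
\begin{equation}\label{Dtg}
D_tg=n\,v[\chi_2]+O_{L^\infty}(1).
\end{equation}

Let $\gamma_{\la\la'}=\min\big((\la/\la')^{1/100},(\la'/\la)^{m+2}\big)$ and define
\begin{multline*}
\ve_\la(t)=\la^{-m-2}+\sum_{\la'}\gamma_{\la\la'}\Big(\|P_{\la'}(g-\delta)\|_{H^2}+\|P_{\la'}v[\chi_2]\|_{H^1}\\
+\|P_{\la'}(n-1,\beta,\chi_2\log\det g^{\rm true})\|_{H^{5/2}}\Big),
\end{multline*}
where $g^{\rm true}$ is the metric before extension. Lemma \ref{le:ell} and Schur's test give
\begin{equation}\label{env}
\ve_\la\les1,\qquad \|\om\ve\|_{\ell^2}\les\EE,\qquad \sum_{\la'\gtrsim\la}(\la/\la')^{1/20}\ve_{\la'}\les\ve_\la .
\end{equation}
We write $f\in\HH^s$ if $\|f\|_{H^s}\les1$ and $\|P_\la f\|_{H^s}\les\ve_\la$ for all $\la$. Since $\ve_\la$ varies slowly, the product rules hold in these classes.

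\subsection{A Strichartz estimate with loss}
Solutions of the wave equation on $\mathbb R^{1+3}$ at frequency $\la$ satisfy
\begin{equation}\label{flat}
\|\pa_{t,x}\varphi\|_{L^3_tL^\infty_x}\les\la^{7/6}\big(\|\pa_{t,x}\varphi(0)\|_{L^2}+\|\Box\varphi\|_{L^1_tL^2_x}\big).
\end{equation}
This is the $L^3_tL^6_x$ Strichartz estimate \cite{GV} followed by Bernstein's inequality.

\begin{lemma}\label{le:str}
The function $c(t)=1+\sup_{\la,Y}\la^{-2/5}\|P_\la Y(t)\|_{L^\infty}$ satisfies $\|c\|_{L^3(I)}\les1$.
\end{lemma}

\begin{proof}
In this proof only, extend the coefficient $g$ using $\chi_3$. Let $(h_\la,v_\la)=P_\la(h[\chi_2],v[\chi_2])$, with $\la$ large. By \eqref{eq:g}, \eqref{eq:v} and Lemma \ref{le:ell},
\[
D_th_\la=nv_\la+O_{L^2}(\la^{-3/2}),\qquad D_tv_\la=ng^{ab}\pa_a\pa_bh_\la+O_{L^2}(\la^{-1/2}),
\]
and $\|(\pa h_\la,v_\la)\|_{L^2}\les\la^{-1}$. Since $\pa_{t,x}g$ is bounded in $L^\infty_tL^6_x$, the metric is $C^{1/2}$ in $(t,x)$.

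Divide $I$ into intervals $I'$ of length at most $r=\la^{-2/3}$, and $\mathbb R^3$ into cubes of side $r$ with centres $x_j$. Let $\varphi_j(x)=\varphi((x-x_j)/r)$, where $\hat\varphi\in C_c^\infty$ and $|\varphi|\ge1$ on the unit cube centred at $0$. On $I'$, the pair $\varphi_j(h_\la,v_\la)$ has frequency $\approx\la$. It solves the above system with the coefficients replaced by $n(t,x_j)$, $\beta(t,x_j)$ and a constant matrix $g(t',x_j)$, $t'\in I'$. The errors, measured in $H^1\times L^2$ and square summed in $j$, are at most
\[
C\la^{-1}(\la r^{1/2}+r^{-1}+\la^{1/2})\les\la^{-1}r^{-1}.
\]
A time dependent translation, a change of time variable and a linear change of space variables turn the frozen system into the flat wave equation. So \eqref{flat} gives $\|(\pa h_\la,v_\la)\|_{L^3(I';L^\infty)}\les\la^{1/6}$. Summing over $O(r^{-1})$ intervals gives $\la^{1/6+2/9}=\la^{7/18}$, and $7/18<2/5$.
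\end{proof}

A \emph{coefficient} is a smooth function of $(x,g,n)$ which is constant for large $|x|$. Any coefficient $a$ satisfies
\begin{equation}\label{holder}
\|a\|_{C^{1/2}}\les1,\qquad \|a\|_{C^{3/5}}\les c,\qquad \|P_\la(aY)\|_{L^\infty}\les c\la^{2/5}.
\end{equation}
The symbol $\sigma_\la(t)$ stands for any sequence with $\sigma_\la\ge c\la^{-1/10}$ and $\sum_\la\sigma_\la\les c$. A \emph{remainder} at frequency $\la$ is a function $r$ with
\[
\|r\|_{L^2}\les\la^{-3/2}\ve_\la,\qquad \|r\|_{L^\infty}\les\sigma_\la .
\]

\begin{lemma}\label{le:comm}
Let $s(D)$ be a smooth multiplier of order zero, localized at frequency $\approx\la$, and let $a$ be a coefficient. Then $[s(D),a]Y$ is a remainder. So is $s(D)f$ for $f$ bounded in $\HH^{3/2}\cap B^{3/2}_{2,1}$.
\end{lemma}

\begin{proof}
The second claim is Bernstein's inequality. For the first, split $Y=\sum P_\nu Y$. The commutator gains a factor $\max(\la,\nu)^{-1/2}$ from the $C^{1/2}$ bound on $a$. This gives the $L^\infty$ estimate, and the $L^2$ estimate for $\nu\gtrsim\la$. For $\nu\ll\la$ only frequencies $\approx\la$ of $a$ contribute, and the $L^2$ norm is $O(\la^{-2}\ve_\la\nu^{1/2})$.
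\end{proof}

\section{The Einstein equations as a half-wave equation}\label{s:half}

All symbols below depend smoothly on the matrix $g$ near $\delta$. A Fourier series in $g$ writes such a symbol as a rapidly convergent sum of terms $a(g)s$, with $s$ independent of $g$. We call this \emph{separating the coefficients}, and we then estimate one term at a time. In the notation $s(g,D)$, the matrix $g=g(t,x)$ stands to the left of the derivatives.

\subsection{The half-wave operator}
Let $p(g,\xi)=(g^{ab}\xi_a\xi_b)^{1/2}$. Fix an even cutoff $\theta_0$, equal to $1$ near $0$ and supported in $[-\frac1{100},\frac1{100}]$. Set $\theta(\eta,\xi)=\theta_0(|\eta|/|\xi|)(1-\theta_0(|\xi|))$. The Weyl paradifferential operator with symbol $p$ is
\[
T_pf(x)=(2\pi)^{-6}\iint e^{ix\cdot(\eta+\xi)}\,(\theta\hat p)(\eta,\xi+\tfrac\eta2)\,\hat f(\xi)\,d\eta\,d\xi,
\]
where $\hat p$ is the Fourier transform of $p(g(t,x),\xi)$ in $x$. It is real and symmetric, and it nearly preserves frequencies. On functions of frequency $\approx\la$,
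\begin{equation}\label{kernel}
T_pf(x)=\iint\mathcal K(g(x-y);y,z)\,f(x-z)\,dy\,dz,
\end{equation}
where $\mathcal K$ is a Schwartz kernel in $(y,z)$ at scale $1/\la$, of mass $O(\la)$. Replacing $g(x-y)$ by $g(x)$ gives $p(g,D)$. We set
\[
\PP_\pm=D_t\mp inT_p,\qquad \PP=\PP_+ .
\]

\begin{lemma}\label{le:Tp}
\begin{enumerate}
\item On frequencies $\approx\la$, the kernel of $T_p-p(g,D)$ is bounded by $C\min(\la^{1/2},c\la^{2/5})\,\la^3(1+\la|x-x'|)^{-10}$.
\item Let $\Phi(x)$ take values in the bounded operators between two Hilbert spaces, and have Fourier support in $|\eta|\les\nu$. Then $\|[T_p,\Phi]\|_{L^2\to L^2}\les\nu\|\Phi\|_{L^\infty}$.
\item $\|f\|_{L^\infty L^2}\les\|f(t_0)\|_{L^2}+\|\PP f\|_{L^1L^2}$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{kernel} and \eqref{holder}. For (2), the kernel bound gives $\|[T_pP_\la,\Phi]\|\les\min(\la,\nu)\|\Phi\|_{L^\infty}$. The terms with $\la\les\nu$ sum geometrically, and the others are almost orthogonal. Since $\sum\nu\|P_\nu n\|_{L^\infty}\les1$, part (2) shows that $[T_p,n]$ is bounded on $L^2$. Also $\pa\beta$ is bounded. So (3) is the usual energy inequality.
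\end{proof}

Let $(\inc\,h)^{pq}=\epsilon^{pai}\epsilon^{qbj}\pa_a\pa_bh_{ij}$ be the flat double curl, and let $J_\la=\la^{-1}P_\la\,\inc$. For $\chi\prec\chi_2$ and $\la\ge2$ define
\[
u^\pm_\la[\chi]=J_\la v[\chi]\pm iT_pJ_\la h[\chi].
\]
These two functions are complex conjugates, have frequency $\approx\la$, and satisfy
\begin{equation}\label{usize}
\|u_\la^\pm\|_{L^2}\les\ve_\la,\qquad \|u^\pm_\la\|_{L^\infty}\les c\la^{7/5}.
\end{equation}
Call a symmetric tensor \emph{transverse to $\xi$} if $g^{ab}\xi_ah_{bc}=0$.

\begin{lemma}\label{le:pol}
There is a symbol $\mathcal R(g,\xi)$ of order zero at frequency $\la$, with values transverse to $\xi$, such that modulo remainders
\[
P_\la v[\chi]=\frac1{2\la}\sum_\pm\mathcal R(g,D)u_\la^\pm[\chi],\qquad
P_\la\pa_ah[\chi]=\frac1{2\la}\sum_\pm\pm\Big(\frac{\xi_a}{p}\mathcal R\Big)(g,D)u^\pm_\la[\chi].
\]
\end{lemma}

\begin{proof}
Let $\Pi(g,\xi)$ be the $g$-orthogonal projection onto transverse traceless tensors. The tensor $\inc(\xi)h$ determines the restriction of $h$ to the plane $\ker\xi$, and hence determines $\Pi h$. This defines $\mathcal R$ with $\mathcal R\,\inc(\xi)=\la^2\Pi$. By Lemma \ref{le:Tp}(1), the right-hand sides equal $\Pi(g,D)P_\la v$ and $\Pi(g,D)P_\la\pa_ah$ modulo remainders.

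Next, $(1-\Pi)h$ is a linear function of $g^{ab}\xi_ah_{bc}$ and $g^{ab}h_{ab}$. Separate the coefficients, and move $g^{ab}$ through the multipliers by Lemma \ref{le:comm}. For $\pa h$ we are left with multipliers of order $0$ applied to $g^{ab}\pa_ah_{bc}$ and $g^{ab}\pa_ch_{ab}$. These lie in $\HH^{3/2}\cap B^{3/2}_{2,1}$ by \eqref{gauge}. For $v$ we have $g^{ab}v_{ab}=0$, and we are left with a multiplier of order $-1$ applied to $\pa_a(g^{ab}v_{bc})$. This lies in $\HH^{1/2}\cap B^{1/2}_{2,1}$ by \eqref{constr}. All these terms are remainders.
\end{proof}

\subsection{Null symbols}
For a symbol $N(g;\eta,\xi)$ put
\[
\Op(N)(f,f')(x)=(2\pi)^{-6}\iint e^{ix\cdot(\eta+\xi)}N(g(t,x);\eta,\xi)\hat f(\eta)\hat f'(\xi)\,d\eta\,d\xi .
\]
Write $\zeta=\eta+\xi$. We consider regions $|\eta|\approx\nu$, $|\xi|\approx\la'$, $|\zeta|\approx\la$ of two types:
\begin{itemize}
\item \emph{low-high}: $2\le\nu\le2^{-10}\la$ and $\la/4\le\la'\le4\la$;
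\item \emph{high-high}: $\nu>2^{-10}\la$ and $\la'\approx\nu\ge2$.
\end{itemize}
Let $\unu=\min(\nu,\la)$. Let $\xi_0=\eta$ in the first case and $\xi_0=\zeta$ in the second. A symbol is \emph{regular} if, as a function of $(g,\xi_0,\xi)$ on the region, it stays bounded under any number of the derivatives $\pa_g$, $\unu\pa_{\xi_0}$, $\la'\pa_\xi$.

Given signs $\pm_1,\pm_2$, define
\[
\nn=\frac{\eta\times\xi}{\la\nu},\qquad
\Omega=\pm_1p(\eta)\pm_2p(\xi)-p(\zeta),\qquad
\Omega'=\pm_1p(\eta)\pm_2p(\xi)+p(\zeta).
\]
The vector $\nn$ is regular, and $|\nn|$ is comparable to the sine of the angle between $\xi_0$ and $\xi$. Also
\begin{equation}\label{Q0}
\Omega\Omega'=2\big(\pm_1\!\pm_2p(\eta)p(\xi)-g^{ab}\eta_a\xi_b\big),
\end{equation}
so $\Omega\Omega'/(\nu\la')$ is regular.

\begin{definition}
A \emph{null symbol} is one of the form
\begin{equation}\label{null}
N=\frac{\la}{\nu\la'}\Big(\nn_a\nn_b\,s^{ab}+\frac{\Omega\Omega'}{\nu\la'}\,s\Big),
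\end{equation}
where $s^{ab}$ and $s$ are regular and supported in the region.
\end{definition}

\begin{proposition}\label{pr:null}
Let $\chi\prec\chi'\prec\chi_2$, $u^\pm=u^\pm[\chi]$ and $\phi^\pm=u^\pm[\chi']$. Then
\begin{equation}\label{struct}
\PP u^+_\la=n\sum\Op(N)(\phi_\nu^{\pm_1},u^{\pm_2}_{\la'})+O_{L^2}(c\,\ve_\la).
\end{equation}
The sum runs over signs, tensor components, and the two types of regions. Each $N$ is a null symbol, independent of time. Moreover
\begin{equation}\label{direct}
\|\Op(N)(\phi^\pm_\nu,u^\pm_{\la'})\|_{L^2}\les c\,\nu^{2/5}\frac\la{\la'}\ve_{\la'},\qquad
\|\PP_\pm u^\pm_\la\|_{L^2}\les c\la^{2/5}\ve_\la .
\end{equation}
\end{proposition}

\begin{proof}
A regular symbol supported in the region has an integrable kernel, which translates the two inputs by $O(1/\unu)$. So \eqref{direct} follows from \eqref{usize}, \eqref{struct} and \eqref{env}. To prove \eqref{struct}, write $h=h[\chi]$ and $v=v[\chi]$.

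\smallskip\noindent\emph{Step 1: gauge terms.} By \eqref{eq:g} and \eqref{eq:v},
\begin{align*}
D_th&=nv+\chi(g_{aj}\pa_i\beta^a+g_{ia}\pa_j\beta^a)+\HH^2,\\
D_tv&=n(g^{ab}\pa_a\pa_bh+\chi Q)+2\pa_i\pa_j(\chi n)+\HH^1 .
\end{align*}
The operator $\inc$ annihilates $\pa_i\pa_j(\chi n)$. The curl in $i$ of $\chi g_{aj}\pa_i\beta^a$ has the form $\pa(\chi g)\,\pa\beta$, which lies in $\HH^1$.

For $a\in\{n,\beta\}$, $f\in\HH^s$ and $s=0,1$ we have $\|[J_\la,a]f\|_{L^2}\les\la^{-s}\ve_\la$. Indeed, the Lipschitz bound for $a$ handles the frequencies $\gtrsim\la$ of $f$, and the $\HH^{5/2}$ bound handles the lower ones. Hence
\[
D_tJ_\la h=nJ_\la v+O_{L^2}(\ve_\la/\la),\qquad D_tJ_\la v=nJ_\la(g^{ab}\pa_a\pa_bh+\chi Q)+O_{L^2}(\ve_\la).
\]
Now apply $D_t$ to \eqref{kernel}. The terms containing differences of $\beta$ have operator norm $O(\la)$, after an integration by parts in $y$. Using \eqref{Dtg}, we get
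\begin{equation}\label{three}
\PP u^+_\la=nJ_\la(\chi Q)+iT_{\dot p}J_\la h+n\mathcal L_\la h+O_{L^2}(\ve_\la),
\end{equation}
where $\dot p=n\,\pa_gp\cdot v[\chi_2]$ and $\mathcal L_\la=J_\la g^{ab}\pa_a\pa_b+T_pT_pJ_\la$.

\smallskip\noindent\emph{Step 2: a substitution rule.} We shall split each term of \eqref{three} into pieces $\la\Op(s)(f,f')$. Here $s$ is regular, and $f$, $f'$ are dyadic parts of functions $aY$, with the cutoff $\chi$ occurring in one of the two coefficients. Thus $\|f\|_{L^\infty}\les c\nu^{2/5}$ and $\|f'\|_{L^2}\les\ve_{\la'}/\la'$. Pieces with $\nu=1$ are $O_{L^2}(c\ve_\la)$.

Adding a remainder to $f$ or $f'$ changes the piece by
\[
O_{L^2}\big(\sigma_\nu(\la/\la')^{1/2}\ve_{\la'}\big).
\]
So does moving a coefficient from an input to the left of $\Op$, since this gains $\unu^{-1/2}$ by \eqref{holder}. These errors sum to $O(c\ve_\la)$.

By Lemma \ref{le:comm} we may therefore bring all coefficients to the left. Writing $\chi=\chi'\chi$, we then put $\chi'$ on the first input and $\chi$ on the second. Finally we substitute the formulas of Lemma \ref{le:pol}, with their symbols evaluated at $g(x)$. The result has the form $n\Op(N)(\phi_\nu^{\pm_1},u_{\la'}^{\pm_2})$, with $\nu\la'N/\la$ regular. It remains to check that $N$ is null.

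After the substitution the two inputs are transverse to $\eta$ and to $\xi$ respectively. We have
\[
\xi-\frac{\xi\cdot\eta}{|\eta|^2}\eta=\frac{\eta\times(\xi\times\eta)}{|\eta|^2},\qquad \zeta\times\xi=-\zeta\times\eta=\eta\times\xi,
\]
and the first identity also holds with $\xi$ and $\eta$ exchanged. Hence:
\begin{itemize}
\item[$(*)$] A factor $\nn$ is gained for each derivative on one input which is contracted with a tensor index of the other input, or which carries a free index acted on by $\inc$.
\end{itemize}

\smallskip\noindent\emph{Step 3: the three terms.} In the second line of \eqref{eq:Q}, rule $(*)$ applies to both derivatives in every term. The first line of \eqref{eq:Q} produces the factor $1-\pm_1\pm_2g^{ab}\eta_a\xi_b/(p(\eta)p(\xi))$, which is covered by \eqref{Q0}.

For $T_{\dot p}$, note that for any symmetric tensor $w$
\begin{equation}\label{dp}
\pa_gp(g,\xi')\cdot w=-\frac{g^{ac}g^{bd}\xi'_a\xi'_b\,w_{cd}}{2p(g,\xi')} .
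\end{equation}
If $\xi'\in\xi+\mathbb R\eta$ and $w$ is transverse to $\eta$, then $(*)$ applies twice.

Finally consider $\mathcal L_\la P_{\la'}h$. If $\la'\ll\la$ or $\la'\gg\la$, only the first part of $\mathcal L_\la$ contributes, and $g^{ab}$ has frequency $\approx\max(\la,\la')$. We write $\pa g^{ab}=-g^{ac}g^{bd}\pa g_{cd}$, and $(*)$ applies to both derivatives on $h$.

If $\la'\approx\la$, write $\mathcal L_\la$ by means of its kernel, using \eqref{kernel}. It has size $\la^3$ and involves the values of $g$ at points $x-y$ with $|y|\les1/\la$, up to rapidly decaying tails. Expand to first order around $g(x)$. By \eqref{holder},
\begin{equation}\label{taylor}
|g(x-y)-g(x)|^2\les c|y|^{11/10},
\end{equation}
so the quadratic error is $O_{L^2}(c\la^{-1/10}\ve_\la)$. The operator $\mathcal L_\la$ vanishes when $g$ is constant. Hence the term of order zero vanishes, and the linear term is a bilinear operator in $(g-\delta,h)$ whose symbol vanishes at $\eta=0$. This symbol is supported in $|\eta|\les\la$. At $|\eta|\approx\nu$ it is therefore $\la^2\nu$ times a regular symbol, which is the size required in Step 2. It depends on $\hat g(\eta)$ only through expressions \eqref{dp} with $\xi'\in\{\xi,\xi+\eta/2\}$. On transverse tensors these are all multiples of the one with $\xi'=\xi$, and $(*)$ applies twice.
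\end{proof}

From now on $u=u[\chi_0]$, $\phi=u[\chi_1]$ and $u_\la=u_\la^+$. The bounds \eqref{usize} and \eqref{direct} hold for $\phi$ as well, by Proposition \ref{pr:null} with $\chi=\chi_1$.

\subsection{Commutation with multipliers}
Let $q$ be a function on $\mathbb R^3$ with values in a separable Hilbert space $\mathsf H$, such that
\begin{equation}\label{C1}
\|q\|_{L^\infty}+\la\|\nabla q\|_{L^\infty}\le1 .
\end{equation}
By Plancherel's theorem, $q(D)$ maps $L^2$ to $L^2(\mathsf H)$ with norm at most $1$. For $\mu\ge2$ let $K=\mu^{1/5}$. We write $q\in\QQ(\la,\mu)$ if in addition the kernel of $q(D)$ is supported in $|z|\le K/\la$. In that case Bernstein's inequality gives $\|(\la\nabla)^jq\|_{L^\infty}\les_jK^{j-1}$ for $j\ge1$.

\begin{lemma}\label{le:peller}
Under \eqref{C1}, $\|[q(D),a]\|\les_s\la^{-s}\|a\|_{C^s}$ for $0<s<1$. If $q\in\QQ(\la,\mu)$, then $\|[q(D),a]\|\les\la^{-1}\log\mu\,\|\pa a\|_{L^\infty}$.
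\end{lemma}

\begin{proof}
Cut the kernel smoothly into the part $|z|\les1/\la$ and the parts $|z|\approx r_j=2^j/\la$, $j\ge1$. By \eqref{C1}, the $j$-th multiplier $q_j$ has supremum $O(2^{-j})$. Split the input among cubes of side $r_j$, and on each cube subtract from $a$ its value at the centre. The outputs have boundedly overlapping supports. So $\|[q_j(D),a]\|$ is at most $C2^{-j}$ times the oscillation of $a$ at scale $r_j$. Now sum in $j$. In the second case there are $O(\log\mu)$ terms.
\end{proof}

\begin{lemma}\label{le:mult}
\begin{enumerate}
\item Under \eqref{C1}, $\|\PP_\pm q(D)u_\la^\pm\|_{L^2}\les c\la^{2/5}\ve_\la$.
\item If $q\in\QQ(\la,\mu)$ and $\mu<\la$, then
\[
\PP q(D)u_\la=n\sum_{\nu>\mu}\Op(\rho N)(\phi_\nu^{\pm_1},u_{\la'}^{\pm_2})+O_{L^2}(c\,\mu^{2/5}\log\mu\;\ve_\la).
\]
For each $\nu$ there are boundedly many terms, and each $N$ is a null symbol. Either $\rho=q(\zeta)$, or $\la'=\la$ and $\rho=\frac\la\nu(q(\zeta)-q(\xi))$.
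\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $T_p$ by $p(g,D)$ using Lemma \ref{le:Tp}(1). Separate the coefficients, and apply Lemma \ref{le:peller} with $s=3/5$, together with \eqref{direct}.

For (2), write
\[
\PP q(D)u_\la=q(D)\PP u_\la-in[T_p,q(D)]u_\la-i[n,q(D)]T_pu_\la-[\beta^a,q(D)]\pa_au_\la .
\]
The last two terms are $O(\ve_\la\log\mu)$ by Lemma \ref{le:peller}. In the first term insert \eqref{struct}. The pieces with $\nu\le\mu$ are bounded by \eqref{direct}. In the others, commute $q(D)$ with the coefficients $na(g)$. By Lemma \ref{le:peller} with $s=1/2$ and \eqref{direct}, the total error is $O(c\la^{-1/10}\ve_\la)$. This gives the terms with $\rho=q(\zeta)$.

In $[T_p,q(D)]u_\la$ we may multiply $q$ by a smooth cutoff to $|\xi|\approx\la$. The resulting kernel $\check q$ satisfies $\|(1+\la|z|)\check q\|_{L^2}\les\la^{3/2}$ and decays rapidly beyond $|z|\approx K/\la$. By Cauchy--Schwarz,
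\begin{equation}\label{L1}
\int|\check q(z)|\,(1+\la|z|)^{3/2}\,dz\les K^2=\mu^{2/5}.
\end{equation}
Insert \eqref{kernel} in the commutator and expand around $g(x)$, as in Step 3 above. By \eqref{taylor} and \eqref{L1} the quadratic error is $O(cK^2\ve_\la)$. The linear term is the bilinear operator in $(g-\delta,u_\la)$ with symbol
\[
-(q(\zeta)-q(\xi))\;\theta(\eta,\xi+\tfrac\eta2)\,\pa_gp(g,\xi+\tfrac\eta2).
\]
On $|\eta|\approx\nu$ this is $\rho=\frac\la\nu(q(\zeta)-q(\xi))$ times a regular symbol, acting on $(P_\nu\pa g,u_\la)$.

Now $\rho=\frac\eta\nu\cdot\int_0^1\la\nabla q(\xi+s\eta)\,ds$ acts as a superposition of translations of the two inputs. By \eqref{L1}, Step 2 above applies with its errors multiplied by $K^2$, and the piece $\nu=1$ is $O(K^2\ve_\la)$. Since $(1-\chi_1)u_\la$ is $O_{L^2}(\la^{-j})$ for all $j$, we may insert $\chi_1$ and move it to the first input. Lemma \ref{le:pol} and \eqref{dp} then give terms $\Op(\rho N)(\phi_\nu^\pm,u_\la)$ with $N$ null.

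It remains to bound those with $\nu\le\mu$. After separating the coefficients, such a term is a superposition, of total mass $O(\la/\nu^2)$, of commutators of $q(D)$ with translates of $\phi_\nu^\pm$, applied to translates of $u_\la$. By Lemma \ref{le:peller} and \eqref{usize} it is $O(c\nu^{2/5}\log\mu\;\ve_\la)$. These bounds sum as claimed.
\end{proof}

\section{The normal form}\label{s:nf}

All space-time norms are taken over $I$. Put
\[
e_\la=\|u_\la\|_{L^\infty L^2},\qquad d_\la=\sum_{\la'\ge2}\gamma_{\la\la'}e_{\la'}+\int_Ic\,\ve_\la\,dt .
\]
Then $(\la/\la')^{1/2}d_{\la'}\les d_\la$ whenever $\la'\gtrsim\la$.

\begin{proposition}\label{pr:nf}
There are $A,\mu_0$, depending only on $m$, with the following property. For all $\la\ge2$, $\mu\ge\mu_0$, all $\mathsf H$ and all $q\in\QQ(\la,\mu)$, we can write $q(D)u_\la=V'+V''$ with
\begin{equation}\label{decomp}
\|\PP V'\|_{L^1L^2}\le A\,\mu^{2/5}\log\mu\;d_\la,\qquad \|V''\|_{L^\infty L^2}\le A\,\mu^{-1/2}d_\la .
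\end{equation}
For $q=1$ we also have $\|\PP V'\|_{L^1L^2}\les\mu\int_Ic\,\ve_\la\,dt+\mu^{-1/30}d_\la$.
\end{proposition}

If $\mu\ge\la$, take $V''=0$ and use Lemma \ref{le:mult}(1). For $\mu<\la$ we argue by induction on the integer part of $\log_2(\la/\mu)$. Implicit constants in the induction do not depend on $A\ge1$ or on $\mu_0$.

Fix one term $\mathcal N=n\Op(\rho N)(\phi_\nu^{\pm_1},u_{\la'}^{\pm_2})$ from Lemma \ref{le:mult}(2), so that $\nu>\mu$. We shall write $\mathcal N=\PP w+f$ with
\begin{equation}\label{goal}
\|w\|_{L^\infty L^2}\les\nu^{-1/2}(1+A\mu^{-1/4})d_\la,\qquad \|f\|_{L^1L^2}\les AK\nu^{-1/30}d_\la .
\end{equation}
When $q=1$ we have $\rho=1$, and the factor $K$ is absent here and in all estimates below.

This suffices. Let $V''$ be the sum of the corrections $w$. Then
\begin{align*}
\|V''\|_{L^\infty L^2}&\le C\mu^{-1/2}(1+A\mu^{-1/4})d_\la,\\
\|\PP V'\|_{L^1L^2}&\le C\mu^{2/5}\log\mu\int_Ic\,\ve_\la\,dt+CAK\mu^{-1/30}d_\la .
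\end{align*}
Since $K\mu^{-1/30}=\mu^{1/6}$, choosing $A$ and then $\mu_0$ large gives the proposition.

\subsection{Division by the resonance function}
We distinguish three cases, and define $B$ and $\ell$ accordingly.
\[
\begin{array}{lll}
\text{I. low-high, }\pm_2=+: & B=\nu^{-2}, & \ell=\nu;\\[2pt]
\text{II. low-high, }\pm_2=-: & B=(\nu\la)^{-1}, & \ell=\la';\\[2pt]
\text{III. high-high:} & B=\nu^{-2}, & \ell=\la'.
\end{array}
\]
In each case $\Omega/\ell$ is regular.

Heron's formula says that the product of the four quantities $\pm p(\eta)\pm p(\xi)-p(\zeta)$ equals
\[
-4\big(p(\eta)^2p(\xi)^2-(g^{ab}\eta_a\xi_b)^2\big)=-4\la^2\nu^2|\nn|_g^2,
\]
where $|\nn|_g^2=g_{ab}\nn^a\nn^b/\det g$. Two of the four factors are $\unu$ times a regular symbol, and the other two are $\la'$ times a regular symbol. In Case II, $\Omega$ is one of the latter, and $\Omega'/\nu$ is regular. In all cases it follows that
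\[
\frac{\la}{\nu\la'}\cdot\frac1\Omega=\frac{B\,s_1}{|\nn|_g^2},\qquad \frac{\la}{\nu\la'}\cdot\frac{\Omega'}{\nu\la'}=B\,s_2,
\]
with $s_1,s_2$ regular. Cut off the first part of \eqref{null} to $|\nn|\gtrsim\nu^{-1/5}$. We obtain $\rho N=i\Omega b+N_0$, where
\[
b=B\rho\Big(s+\big(1-\theta_0(\nu^{1/5}|\nn|)\big)\frac{\nn_a\nn_b}{|\nn|_g^2}\,s^{ab}\Big)
\]
with new regular symbols $s,s^{ab}$. The symbol $N_0$ is supported in $|\nn|\le\nu^{-1/5}$, and it is $O(\nu^{-2/5}\la/(\nu\la'))$.

Derivatives in $g$ do not affect these bounds, so we separate the coefficients. It suffices to treat $a(g)b$ with $b$ independent of $g$. Define
\[
\|b\|_0=\sup_\xi\|b(\cdot,\xi)\|_{L^2_\eta},\qquad \|b\|_1=\|b\|_0+\nu\|\pa_\eta b\|_0+\la'\|\pa_\xi b\|_0 .
\]
For fixed $\xi$, the part of the region where $|\nn|\le\vartheta$ has measure $O(\vartheta^2\unu^3)$. Each normalized derivative of $\nn_a\nn_b/|\nn|_g^2$ costs a factor $|\nn|^{-1}$, whose square is only logarithmically non-integrable. The factor $\rho$ is bounded. Each derivative $\unu\pa_\eta$ or $\la\pa_\xi$ of $\rho$ costs at most $K\le\nu^{1/5}$. Therefore
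\begin{equation}\label{bbounds}
\|b\|_0\les B\unu^{3/2},\qquad \|b\|_1\les K\log\nu\,\frac{\la'}\la B\unu^{3/2},\qquad
\|N_0\|_0\les\nu^{-1/10}(\la/\la')^{1/2}.
\end{equation}
Set $\Theta=K\nu^{-1/10}\log\nu\,(\la/\la')^{1/2}$. In each of the three cases \eqref{bbounds} gives
\begin{equation}\label{numer}
\|b\|_0\les\nu^{-1/2}(\la/\la')^{1/2},\qquad \ell^{2/5}\|b\|_1+\ell\,\unu^{-3/5}\|b\|_0\les\Theta .
\end{equation}

\subsection{The basic identity}
Let $q'(\xi)$ be the inverse Fourier transform of $b(\cdot,\xi)$, regarded as an element of $\mathsf H'=L^2(\mathbb R^3_y;\mathsf H)$. Let $\tilde a$ be $a(g)$ smoothly truncated to frequencies at most $\unu/100$. Write $\phi=\phi_\nu^{\pm_1}$. Define
\[
V=q'(D)u_{\la'}^{\pm_2},\qquad \Phi(t,x):\mathsf H'\to\mathsf H,\quad F\mapsto\tilde a(t,x)\int\phi(t,x-y)F(y)\,dy .
\]
Then
\[
\Phi V=\tilde a\,\Op(b)(\phi,u_{\la'}^{\pm_2}),\qquad \|\Phi\|_{L^\infty}\les\|\phi\|_{L^2}\les1 .
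\]
By Plancherel's theorem,
\begin{equation}\label{Vsize}
\|V\|_{L^2}\les\|b\|_0\|u_{\la'}\|_{L^2},\qquad \|(1+\nu|y|)V\|_{L^2}\les\|b\|_1\|u_{\la'}\|_{L^2}.
\end{equation}
In particular $\|\Op(b)(\phi,\cdot)\|_{L^2\to L^2}\les\|b\|_0$ for any symbol $b$. So the contribution of $N_0$ is $O_{L^2}(\Theta\ve_{\la'})$.

\begin{lemma}\label{le:id}
We have
\[
\PP(\Phi V)-\Phi\,\PP_{\pm_2}V=in\,a(g)\Op(\Omega b)(\phi,u_{\la'}^{\pm_2})+O_{L^2}(c\,\Theta\,\ve_{\la'}).
\]
Moreover $[\PP,\Phi]$ is bounded from $L^2(\mathsf H')$ to $L^2(\mathsf H)$, with norm $O(c\nu)$.
\end{lemma}

\begin{proof}
The left-hand side equals $(D_t\Phi)V-in(T_p\Phi\mp_2\Phi T_p)V$. By \eqref{holder} and \eqref{Dtg},
\begin{equation}\label{atilde}
\|\pa\tilde a\|_{L^\infty}+\|D_t\tilde a\|_{L^\infty}\les c\,\unu^{2/5},\qquad \|\tilde a-a(g)\|_{L^\infty}\les c\,\unu^{-3/5}.
\end{equation}
By \eqref{direct} and Lemma \ref{le:Tp}(1), $D_t\phi=\pm_1in\,p(g,D)\phi+O_{L^2}(c\nu^{2/5})$. This shows that $\|D_t\Phi\|_{L^\infty}\les c\nu$. With Lemma \ref{le:Tp}(2), the last claim follows.

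Evaluate the equation for $\phi$ at $x-y$, and replace the values of $\beta,n,g$ at $x-y$ by their values at $x$. They differ by at most $Cc\,\nu^{-3/5}(1+\nu|y|)$, and they multiply functions of $L^2$ norm $O(\nu)$. Cauchy--Schwarz in $y$ and \eqref{Vsize} give
\[
(D_t\Phi)V=\pm_1in\,\tilde a\,\Op(p(\eta)b)(\phi,u_{\la'}^{\pm_2})+O_{L^2}(c\nu^{2/5}\|b\|_1\ve_{\la'}).
\]

Next, $V$ has frequency $\approx\la'$ and $\Phi V$ has frequency $\approx\la$. Replace $T_p$ by $p(g,D)$ in both places. In Cases II and III this costs $c\la'^{2/5}\|V\|_{L^2}$, by Lemma \ref{le:Tp}(1). In Case I the error is the commutator of $\Phi$ with the kernel in that lemma. Since $\|\pa\Phi\|_{L^\infty}\les\nu$, it costs only $c\la^{2/5}(\nu/\la)\|V\|_{L^2}\le c\nu^{2/5}\|V\|_{L^2}$. Commuting $p(g,D)$ with $\tilde a$ costs $c\,\unu^{2/5}\|V\|_{L^2}$. Thus
\[
(T_p\Phi\mp_2\Phi T_p)V=\tilde a\,\Op\big((p(\zeta)\mp_2p(\xi))b\big)(\phi,u_{\la'}^{\pm_2})+O_{L^2}(c\,\ell^{2/5}\|b\|_0\ve_{\la'}).
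\]
The main terms add up to $in\,\tilde a\,\Op(\Omega b)(\phi,u_{\la'}^{\pm_2})$. Replacing $\tilde a$ by $a(g)$ costs $c\,\unu^{-3/5}\ell\,\|b\|_0\ve_{\la'}$. All errors are covered by \eqref{numer}.
\end{proof}

The errors found so far have $L^1L^2$ norm $O(\Theta d_{\la'})$, which is acceptable in \eqref{goal}. It remains to deal with $\Phi\,\PP_{\pm_2}V$.

\subsection{Cases II and III}
Take $w=\Phi V$. Its bound follows from \eqref{Vsize} and \eqref{numer}. The multiplier $q'/(C\|b\|_1)$ satisfies \eqref{C1} at frequency $\la'$. Since $\ell=\la'$, Lemma \ref{le:mult}(1) and \eqref{numer} give
\[
\|\Phi\,\PP_{\pm_2}V\|_{L^2}\les c\,\la'^{2/5}\|b\|_1\ve_{\la'}\les c\,\Theta\,\ve_{\la'}.
\]
This proves \eqref{goal} in these cases.

\subsection{Case I}
Here we use the induction hypothesis, at the level $\mu'=\nu^{9/8}$. For large $\mu_0$ we have $\mu'\ge8\mu$, so $\la'/\mu'\le\frac12\la/\mu$, and the hypothesis is available for $(\la',\mu')$.

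Let $q''$ be obtained from $q'$ by smoothly cutting off its kernel to $|z|\le\mu'^{1/5}/\la'=\nu^{9/40}/\la'$. Each derivative $\la'\pa_\xi$ of $q'$ costs at most $\nu^{1/5}$, and $1/5<9/40$. Hence $\|q'-q''\|_{L^\infty}\les\nu^{-10}$. By \eqref{bbounds},
\[
q''/(CK\nu^{-1/2}\log\nu)\in\QQ(\la',\mu').
\]
Apply \eqref{decomp} to this multiplier, and add $(q'-q'')(D)u_{\la'}$ to the small part. We get $V=V_1+V_2$ with
\begin{align*}
\|\PP V_1\|_{L^1L^2}&\les AK\nu^{-1/2+9/20}\log^2\nu\;d_\la=AK\nu^{-1/20}\log^2\nu\;d_\la,\\
\|V_2\|_{L^\infty L^2}&\les AK\nu^{-1/2-9/16}\log\nu\;d_\la=AK\nu^{-17/16}\log\nu\;d_\la .
\end{align*}
Take $w=\Phi V_1$. Then $\|w\|_{L^2}\les\|V\|_{L^2}+\|V_2\|_{L^2}$, which gives the first bound in \eqref{goal}. Also
\[
\PP w=[\PP,\Phi]V-[\PP,\Phi]V_2+\Phi\,\PP V_1 .
\]
The first term is given by Lemma \ref{le:id}. By the last claim of that lemma, the second term is $O(AK\nu^{-1/16}\log\nu\;d_\la)$ in $L^1L^2$. The third is $O(AK\nu^{-1/20}\log^2\nu\;d_\la)$. This proves \eqref{goal}, and with it Proposition \ref{pr:nf}. \qed

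\section{Proof of Proposition \ref{pr:local}}\label{s:local}

\subsection{High frequencies}
Apply Proposition \ref{pr:nf} with $q=1$, and Lemma \ref{le:Tp}(3) to $V'$. For all $\mu\ge\mu_0$,
\[
e_\la\les\ve_\la(t_0)+\mu\int_Ic\,\ve_\la\,dt+\mu^{-1/30}d_\la .
\]
Multiply by $\om(\la)$ and take the $\ell^2$ norm, which is finite because the solution is smooth. By Schur's test and \eqref{env}, $\|\om d\|_{\ell^2}\les\|\om e\|_{\ell^2}+\int_Ic\,\EE$. Fix $\mu$ large enough to absorb $\|\om e\|_{\ell^2}$. Lemma \ref{le:str} gives
\[
\|\om e\|_{\ell^2}\les\EE(t_0)+\|\EE\|_{L^2(I)} .
\]

Modulo $\HH^{1/2}$, the components of $\chi_0W$ are combinations of $\pa^2h[\chi_0]$ and $\pa v[\chi_0]$ with coefficients. By Lemmas \ref{le:comm} and \ref{le:pol},
\[
\|P_\la(\chi_0W)\|_{L^2}\les e_\la+\la^{-1/2}\ve_\la,
\]
where $e_1=0$. Splitting the sum at a large frequency gives $\|\om\la^{-1/2}\ve_\la\|_{\ell^2}\le\kappa\EE+C_\kappa\om(1)$ for any $\kappa>0$. Recall that $\EE=\om(1)+\alpha$. For $\tau\le\kappa^2$ we obtain
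\begin{equation}\label{high}
\|\chi_0W(t_1)\|_{L^2_\om}\les\alpha(t_0)+\kappa\bar\alpha+C_\kappa\,\om(1).
\end{equation}

\subsection{Low frequencies}
The last term in \eqref{high} is present because $h$ and $v$ need not vanish when the curvature does. We remove it using the Bianchi equations, which are linear in $W$. In the orthonormal frame, \eqref{bianchi} gives a symmetric hyperbolic system
\begin{equation}\label{sym}
(\pa_t+M^j\pa_j)(\chi_0W)=M^0\,\chi_0W+M^j(\pa_j\chi_0)W .
\end{equation}
The $M^j$, $j=1,2,3$, are Hermitian and depend smoothly on $(g,n,\beta)$. The matrix $M^0$ is linear in $(\pa g,k,\pa n,\pa\beta)$. By Lemma \ref{le:ell}, $\|(\pa M^j,M^0)\|_{H^1_\om}\les\EE$. Let $\Lambda_0\ge C_\kappa/\kappa$ be a large constant.

\smallskip\noindent\emph{The case $m\ge1$.} Here $\om(1)=1$. If $\bar\alpha\ge\Lambda_0$, the last term of \eqref{high} is at most $\kappa\bar\alpha$, and we are done. Otherwise, use that $(\pa M^j,M^0)$ is $O(1+\alpha)$ in $H^{m+1}\subset L^\infty$. The classical $H^m$ energy estimate for \eqref{sym} gives
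\begin{equation}\label{lowm}
\|\chi_0W(t_1)\|_{H^m}\les\alpha(t_0)+\int_I(1+\alpha)\alpha\,dt\les\alpha(t_0)+\tau(1+\Lambda_0)\bar\alpha .
\end{equation}

\smallskip\noindent\emph{The case $m=0$.} We may assume $\bar\alpha>0$, and we know that $\bar\alpha\les1$. Take $\Lambda=\Lambda_0/\bar\alpha\ge1$ in \eqref{weights}. The last term of \eqref{high} is then at most $\kappa\bar\alpha$, so \eqref{high} controls $(1-S_\Lambda)\chi_0W$.

For the remaining part, split $M=S_\Lambda M+\widetilde M$. By the definition of $\om$,
\[
\|S_\Lambda(\pa M^j,M^0)\|_{L^\infty}\les\Lambda\EE,\qquad \|\widetilde M^j\|_{L^\infty}+\|(\pa\widetilde M^j,\widetilde M^0)\|_{L^6}\les\EE .
\]
Apply $S_\Lambda$ to \eqref{sym}, and write $\widetilde M^j\pa_j=\pa_j\widetilde M^j-(\pa_j\widetilde M^j)$. By Bernstein's inequality and the Lipschitz commutator bound, $S_\Lambda\chi_0W$ solves the system with principal coefficients $S_\Lambda M^j$, with a source of $L^2$ norm $O(\Lambda\EE\alpha)$. Since $\Lambda\EE=1+\Lambda\alpha$,
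\begin{equation}\label{low0}
\|S_\Lambda\chi_0W(t_1)\|_{L^2}\les\alpha(t_0)+\int_I(1+\Lambda\alpha)\alpha\,dt\les\alpha(t_0)+\tau(1+\Lambda_0)\bar\alpha .
\end{equation}

Choose $\tau$ with $\tau(1+\Lambda_0)\le\kappa$. The implicit constants in \eqref{high}, \eqref{lowm} and \eqref{low0} do not depend on $\kappa$. Renaming $\kappa$ proves the proposition. \qed

\section{Propagation of regularity}\label{s:high}

Let $m\ge1$. By Section \ref{s:L2}, \eqref{boot} and the bound $\A_0(t)\les\A_0(0)$ hold on $[0,T]$. By \eqref{tame}, in each chart,
\[
\sum_{j\le m}\|\nabla^jW\|_{L^2(B_2)}\les\|W\|_{H^m(B_3)}+\kappa\alpha+C_\kappa\|W\|_{L^2(B_3)} .
\]
Next, differentiate $\curl k=H$, $\mathrm{div}\,k=0$ and $\Ric=E+k^2$ up to $m$ times, and integrate by parts. The commutator terms and the derivatives of $k^2$ are products of the type in \eqref{tame}. The only other term is $\int\Ric*\nabla^jk*\nabla^jk$ with $1\le j\le m$. It is bounded by $C\|\nabla^jk\|_{L^4}^2\le\kappa\A_m^2+C_\kappa\A_0^2$. Hence
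\[
\A_m\les\sum_{j\le m}\|\nabla^jW\|_{L^2(\Si_t)}+\A_0 .
\]
Sum Proposition \ref{pr:local} over the charts as in Section \ref{s:L2}, with $\kappa$ small depending on $m$. On every interval $I=[t_0,t_1]\subset[0,T]$ of length at most $\tau$ we get
\[
\sup_I\A_m\les\A_m(t_0)+\A_0(0).
\]
The number of such intervals needed to cover $[0,T]$ depends only on $m$. So $\A_m(t)\les\A_m(0)$ on $[0,T]$.

Finally consider $\D^j\R$ for $j\le m$. A derivative $\D$ in a direction tangent to $\Si_t$ acts on components as $\nabla+k*$. A normal derivative can be commuted inwards until it falls on $\R$, at the cost of terms $\D^{j_1}\R*\D^{j_2}\R$. The Bianchi equations then turn it into a tangential derivative. By induction, each component of $\D^j\R$ is a linear combination of components of $\nabla^jW$ and of products of the type in \eqref{tame}, with $Z=W$. Summing \eqref{tame} over the charts gives $\|\D^j\R\|_{L^2(\Si_t)}\les\A_m(t)$. This completes the proof of Theorem \ref{th:small}, and hence of Theorem \ref{th:main}. \qed

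\begin{thebibliography}{99}

\bibitem{AIT} A. Ai, M. Ifrim, D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. 235 (2024); arXiv:2110.15296.

\bibitem{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{AM} L. Andersson, V. Moncrief, \emph{Elliptic-hyperbolic systems and the Einstein equations}, Ann. Henri Poincar\'e 4 (2003).

\bibitem{BC} H. Bahouri, J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{CK} D. Christodoulou, S. Klainerman, \emph{The Global Nonlinear Stability of the Minkowski Space}, Princeton University Press, 1993.

\bibitem{Cz} S. Czimek, \emph{The localised bounded $L^2$-curvature theorem}, arXiv:1807.08306.

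\bibitem{CB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952).

\bibitem{GV} J. Ginibre, G. Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. 133 (1995).

\bibitem{HKM} T. Hughes, T. Kato, J. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977).

\bibitem{K} S. Klainerman, \emph{PDE as a unified subject}, Geom. Funct. Anal., Special Volume (2000).

\bibitem{KM} S. Klainerman, M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{KR1} S. Klainerman, I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. 161 (2005).

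\bibitem{KR2} S. Klainerman, I. Rodnianski, \emph{On the breakdown criterion in general relativity}, J. Amer. Math. Soc. 23 (2010).

\bibitem{KRS} S. Klainerman, I. Rodnianski, J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015); arXiv:1204.1767.

\bibitem{L} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. 5 (1998).

\bibitem{MR} G. Moschidis, I. Rodnianski, \emph{On well-posedness for the timelike minimal surface equation}, preprint, 2022.

\bibitem{Pel} V. V. Peller, \emph{Hankel operators in the perturbation theory of unitary and self-adjoint operators}, Funct. Anal. Appl. 19 (1985).

\bibitem{Pe} P. Petersen, \emph{Convergence theorems in Riemannian geometry}, in Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

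\bibitem{ST} H. Smith, D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005).

\bibitem{Sz1} J. Szeftel, \emph{Parametrix for wave equations on a rough background I--IV}, 2012; Part I is arXiv:1204.1768.

\bibitem{Sz2} J. Szeftel, \emph{Sharp Strichartz estimates for the wave equation on a rough background}, arXiv:1301.0112.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{Ta1} D. Tataru, \emph{Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation}, Amer. J. Math. 122 (2000).

\bibitem{W} Q. Wang, \emph{Rough solutions of Einstein vacuum equations in CMCSH gauge}, arXiv:1201.0049.

\bibitem{Y} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).

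\end{thebibliography}

\end{document}
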